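# Indistinguishability Obfuscation of Quantum Circuits, and Non-Interactive Succinct Arguments for QMA

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct indistinguishability obfuscation (iO) for quantum circuits in the plain model. Earlier general-purpose constructions were proved secure only relative to oracles. We assume iO for classical circuits and learning with errors (LWE), both subexponentially secure against quantum adversaries.

We obtain two main results:

- There is a classical polynomial-time obfuscator for quantum circuits, with classical output. Circuits that implement the same operator, or exponentially close operators, have indistinguishable obfuscations. This covers unitary circuits, bounded-error circuits computing classical functions, and QMA verifiers.
- Every problem in QMA has a publicly verifiable succinct non-interactive argument in which the reference string, the proof and the verifier are all classical. In a variant, the verifier reads only a constant number of bits of the proof.

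The key component is a gadget that hides whether a qubit has passed through two consecutive Hadamard gates.

## 1 Introduction

Classical proofs can be made locally checkable [AS98, ALM+98]. If soundness is required only against efficient provers, they can also be made very short [SW14]. For quantum proofs, the first statement is the quantum PCP conjecture. Sun and Vidick [SV26a] relaxed the conjecture by allowing interaction, and asked whether cryptography can then remove the interaction. Specifically, they asked for a non-interactive succinct argument for QMA, or a non-interactive argument with constant query complexity.

They proposed a Fiat–Shamir transformation, but there is now evidence that no generic transformation of this kind exists for quantum messages [ST26]. The other classical route uses indistinguishability obfuscation [BGI+01, SW14] and needs no random oracle. Its quantum version requires iO for quantum circuits, a notion studied since [AF16]. Constructing it in the plain model has remained open, even assuming iO for classical circuits, and even for circuits that always reject [BGMS25, BMM26, GGHL26].

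We give such a construction, and derive from it both kinds of argument that Sun and Vidick asked for.

### 1.1 Our formulation

Let $C$ be a quantum circuit with $n$ input qubits and some ancillas. Its *block* is the operator
$$[C]=(I\otimes\langle 0\cdots0|)\,C\,(I\otimes|0\cdots0\rangle).$$
If $C$ implements a unitary and returns its ancillas to zero, then $[C]$ is that unitary. The acceptance operator of a QMA verifier is also a block.

**Definition 1.1** (Obfuscation of blocks, informal). An obfuscator is a classical randomized algorithm that maps the description of $C$ to the description of a circuit $\widetilde C$, such that:

- $[\widetilde C]$ is a fixed positive constant times $[C]$, exactly or up to negligible error;
- circuits of the same size and with the same block give computationally indistinguishable outputs.

**Remark 1.2.** The constant factor is removed by repetition or by amplitude amplification (Section 8).

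### 1.2 Main results

Both theorems assume subexponentially secure post-quantum classical iO and subexponential LWE, as stated in Assumption 4.3.

**Theorem 1.3** (Informal version of Theorems 7.6 and 8.1). There is a polynomial-time obfuscator as in Definition 1.1. Security extends to circuits whose blocks are within $2^{-3n-2\lambda}$ in operator norm, where $\lambda$ is the security parameter. In particular, there is iO for all bounded-error quantum circuits that compute classical functions.

**Theorem 1.4** (Informal version of Theorem 9.2). Every problem in QMA has:

1. witness encryption with classical encryption and classical ciphertexts;
2. a publicly verifiable zero-knowledge non-interactive argument with $\lambda$-bit proofs;
3. a publicly verifiable non-interactive argument in which the verifier reads $O(1)$ bits of a $\mathrm{poly}(\lambda)$-bit proof.

In the two arguments, the reference string, the proof and the verifier are classical. Verification takes time $\mathrm{poly}(|x|,\lambda)$, independently of the witness length and of the running time of the QMA verifier.

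**Remark 1.5.** These proof lengths give soundness for an instance chosen before the reference string. Adaptive soundness holds with proofs of length $\mathrm{poly}(|x|,\lambda)$. Post-quantum classical iO is itself an assumption, for which there are candidate constructions.

### 1.3 Open questions

Our notion of equivalence concerns operators, and requires them to be exponentially close.

**Question 1.6.** Is there plain-model iO for circuits that discard qubits and implement the same channel? Is there for unitaries that are only negligibly close?

Apart from symmetric-key tasks, LWE enters our proof only through Lemma 6.3.

**Question 1.7.** Do classical iO and one-way functions suffice?

### 1.4 Related works

**Obfuscation of quantum circuits.** From classical iO, Broadbent and Kazmi [BK21] obfuscate circuits with logarithmically many non-Clifford gates. Relative to a classical oracle, there are obfuscators for null circuits [BM22], for pseudo-deterministic circuits [BKNY23, BBV24, BGMS25], for unitaries [HT25] and for channels [COQC26]. Replacing the oracle by iO in these schemes is a heuristic. Barhoush, Morimae and Movassagh [BMM26] rule out a restricted class of black-box reductions basing witness encryption for QMA on falsifiable assumptions. Our proof assumes iO itself, is non-uniform, and loses a factor exponential in the circuit size.

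**Arguments for QMA.** Interactive succinct arguments are known from LWE [MNZ24] and from collapsing hash functions [BM26]. They are also known in the quantum random oracle model [CH26], through the oracle proofs of [SV26b]. The publicly verifiable non-interactive arguments that we know of use an oracle or a heuristic instantiation of one [BM22, BJRT25, BGMS25, CVQC26]. Basing publicly verifiable classical verification of quantum computation on iO is posed as an open problem in [BGMS25]. Our deduction of Theorem 1.4 from obfuscation follows [SW14, BM22].

**Hidden cosets.** The closest technique is in the one-shot signatures of Shmueli and Zhandry [SZ25]. They attach a pseudorandom coset to each hash value, relax a Fourier-basis test using subspace hiding [Zha19], and embed an LWE-based two-to-one function. We use all three ideas. We also use the two modes of the claw-free functions of [BCM+18, Mah18], Kilian's randomization of products [Kil88], and the punctured programs and hidden triggers of [SW14].

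**Rewriting.** Hybrid arguments that follow a proof of equivalence appear in [JJ22]. Obfuscation by local rewriting is proposed in [CCMR24], and for quantum circuits in [GGHL26]. Our rewriting uses linear combinations of unitaries [CW12] and the path-sum proof of $\mathsf{BQP}\subseteq\mathsf{PSPACE}$ [BV97]. See [Amy18, Vil23] for calculi of path sums.

## 2 Technical Overview

### 2.1 Layered programs

We write a computation as Hadamard layers separated by classical reversible maps. In each layer some wires, called *up*, receive a Hadamard gate. The others, called *down*, form a *label*. The obfuscator encrypts the label and scrambles the up wires by a label-dependent affine map and signs. Such a scrambling passes through a Hadamard layer. The obfuscator then applies classical iO to the maps between layers.

Punctured programming shows that this hides how labels are named and which affine coordinates are used. It does not show that $HH$ is indistinguishable from the identity, because it cannot move a wire between the label and the up register.

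### 2.2 Hiding two Hadamard gates

LWE supplies the missing step. Let $a$ be a bit and let $r$ be a register in uniform superposition. Send both through two Hadamard layers, while the label holds $F(a,r)$.

- If $F$ is injective, the label determines $a$. Up to a change of coordinates, $a$ is down.
- If $F(a,r)=f(\tau^a r)$ for a permutation $\tau$, the label is just a new name for $r$, and $a$ is up.

LWE gives a function with two such indistinguishable modes, apart from rare overflows that we remove separately.

This argument needs $a$ to be available while $r$ is being prepared, which fails for a wire in the middle of a computation. We therefore apply it to an auxiliary wire. After relaxing two tests along a hidden direction, the auxiliary wire can exchange roles with any other wire. We call the resulting gadget a *guard*.

### 2.3 From local rules to all equivalences

Guards make a few local circuit identities undetectable. Subexponential security lets us apply exponentially many of them, provided that every intermediate circuit has polynomial size.

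To find such a sequence, we obfuscate an average of exponentially many *branches*, indexed by a register in uniform superposition. Half of the branches carry the circuit $C$. The other half cancel in pairs and serve as scratch space. We take a tiny batch of copies of $C$, isolate one matrix entry, and expand it depth-first into paths. The paths add up to an integer, which is the same for an equivalent circuit $C'$. Running the expansion backwards for $C'$ converts this entry. We repeat for every entry and every batch.

## 3 Organization

Section 4 contains preliminaries. Section 5 defines layered programs and their compiler, and Section 6 analyzes guards. Section 7 proves security for equal blocks and Section 8 for close blocks. Section 9 gives the applications to QMA.

## 4 Preliminaries

### 4.1 Circuits and blocks

Circuits use NOT, CNOT, Toffoli and Hadamard gates. The *size* is the number of gates plus the number of qubits. A circuit to be obfuscated must have an even number of Hadamard gates; Remark 8.3 treats other circuits. For size $s$, the entries of the block are then integer multiples of $2^{-s}$. Let
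$$D_{pq}=H_pH_q\,\mathrm{CZ}_{pq}\,H_pH_q=\tfrac12(I+X_p+X_q-X_pX_q).$$

**Lemma 4.1** (Normal form). After adding two idle qubits, a circuit of size $s$ is a product of $O(s)$ operators, each a gate $D_{pq}$ or a $Z$ gate with at most two controls.

*Proof.* A direct calculation gives $G_{pq}:=\mathrm{CZ}_{pq}D_{pq}\mathrm{CZ}_{pq}=\mathrm{SWAP}_{pq}H_pH_q$, an identity used in [AA15]. Since $G_{pq}Z_qG_{pq}=X_p$, a controlled NOT on $p$ is a controlled $Z$ on any unused wire $q$, conjugated by $G_{pq}$. This gives SWAP, and hence $H_pH_q$. Replace each $H_p$ in the circuit by $H_pH_q$ for one fixed idle wire $q$. That wire receives an even number of Hadamard gates. ∎

**Lemma 4.2** (Arithmetic of blocks). From circuits with blocks $A_1,\dots,A_8$, one can efficiently build circuits with blocks $A_1A_2$ and $\frac18\sum_iA_i$. From a Boolean circuit computing a function $\nu$ with values in $2^{-b}\mathbb Z\cap[-1,1]$, one can build a circuit with block $\mathrm{diag}(\nu)$. If the domain of $\nu$ is $\{0,1\}^{2n}$, one can also build one with block $2^{-n}\sum_{x,y}\nu(x,y)|y\rangle\langle x|$.

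*Proof.* For products, use separate ancillas. For averages, control the circuits on three ancillas, with Hadamard gates on those ancillas before and after. A controlled $H_pH_q$ is obtained by applying twice the sequence "$H_p$, then a controlled SWAP". For $\mathrm{diag}(\nu)$, average a sign over $b+1$ ancillas. For the last claim, prepare $y$ uniformly, apply $\mathrm{diag}(\nu)$, swap $x$ with $y$, and apply Hadamard gates to $x$. ∎

### 4.2 Cryptographic assumptions

Two distributions are *$(T,\varepsilon)$-indistinguishable* if no non-uniform quantum circuit of size $T$ distinguishes them with advantage more than $\varepsilon$.

**Assumption 4.3.** There is a constant $\mu\in(0,1)$ such that the following hold for all large $d$.

1. *(iO)* There is a classical probabilistic polynomial-time algorithm $\mathrm{iO}(1^d,\cdot)$ that maps each Boolean circuit to an equivalent one. Equivalent circuits of the same size, at most $d$, have $(2^{d^\mu},2^{-d^\mu})$-indistinguishable images.
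2. *(LWE [Reg09])* Let $q=2^{\lceil d^\mu\rceil}$ and $m=3d\log q$. Let $\mathbf A\in\mathbb Z_q^{m\times d}$ and $\mathbf s\in\mathbb Z_q^d$ be uniform. Let $\mathbf e$ have independent discrete Gaussian entries of width $2\sqrt d$, truncated to $[-d,d]$. Then $(\mathbf A,\mathbf{As}+\mathbf e)$ is $(2^{d^\mu},2^{-d^\mu})$-indistinguishable from uniform.

The second item gives subexponentially secure pseudorandom generators and puncturable pseudorandom functions (PRFs); see [SW14]. A key punctured at fixed points evaluates the PRF everywhere else, and the values at those points remain pseudorandom given that key.

**Fact 4.4** ([MP12]). One can efficiently sample $\mathbf A$, within statistical distance $2^{-d}$ of uniform, together with a trapdoor. The trapdoor efficiently recovers $(\mathbf s,\mathbf e)$ from $\mathbf{As}+\mathbf e$ whenever $\|\mathbf e\|_\infty<q/4m$. By counting, a uniform vector has this form with probability at most $2^{-d}$.

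## 5 Formulation of Layered Programs

### 5.1 Layered programs

**Definition 5.1** (Link). A *link* is a matrix indexed by bit strings, with entries in $\{0,\pm1\}$ and at most one nonzero entry in each row and column. It is specified by two Boolean circuits. One maps a column index to the position and sign of its nonzero entry, or to $\bot$. The other does the same for rows.

**Definition 5.2** (Layered program). A *program* $P$ is a sequence of links $M_0,\dots,M_L$, with widths $k_1,\dots,k_L$. *Layer* $j$ lies between links $j-1$ and $j$. Its basis states are pairs $(y,v)\in\{0,1\}^\ell\times\mathbb F_2^{k_j}$, where $y$ is called the *label*. The layer acts as $\mathsf H_j=I\otimes H^{\otimes k_j}$, and the program acts as
$$[P]=M_L\mathsf H_L\cdots M_1\mathsf H_1M_0.$$

A program yields a quantum circuit with block $[P]$. For each link, compute the output and a failure flag into fresh qubits, apply the sign, and erase the input using the second Boolean circuit.

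Let $\mathcal G$ be the group of operators $|v\rangle\mapsto\pm(-1)^{a\cdot v}|\Lambda v+b\rangle$, with $\Lambda$ invertible over $\mathbb F_2$. It is closed under the map $g\mapsto\hat g=H^{\otimes k}gH^{\otimes k}$, which exchanges $X$ with $Z$ and sends $\Lambda$ to $\Lambda^{-T}$.

**Definition 5.3** (Change of frame). Let $Y$ contain all the labels of layer $j$ used by $M_{j-1}$ or $M_j$. Let $\pi$ be an injective renaming of $Y$, and let $\gamma:Y\to\mathcal G$. Put
$$S=\sum_{y\in Y}|\pi(y)\rangle\langle y|\otimes\gamma(y),\qquad \hat S=\sum_{y\in Y}|\pi(y)\rangle\langle y|\otimes\widehat{\gamma(y)}.$$
The *change of frame* replaces $M_{j-1}$ by $SM_{j-1}$ and $M_j$ by $M_j\hat S^T$.

Since $\mathsf H_jS=\hat S\mathsf H_j$, a change of frame preserves $[P]$.

### 5.2 The compiler

**Parameters.** In Sections 5–7, adversaries have size $2^t$, and $d_0\ge(2t)^{1/\mu}$ is a large LWE dimension, fixed in Theorem 7.6. Let $\kappa$ be the bit length of an LWE secret in dimension $d_0$, and let $\delta=2^{-d_0^\mu}$.

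*Small* means bounded by a fixed polynomial in $d_0$. All programs below have a small number of layers, small labels and small link circuits. Labels are padded to a common length $\ell$. Every hybrid is described afresh from one of finitely many templates, so one polynomial bounds them all. The PRF and iO parameters are chosen after this polynomial and do not affect it.

**Definition 5.4** (The compiler). $\mathtt{Comp}(P)$ prefixes every label with a tag bit $0$. For each layer it samples independent puncturable PRFs $F_1,F_2,F_3$ and applies the change of frame
$$\pi(y)=\big(F_1(y),\ F_2(F_1(y))\oplus y\big),\qquad \gamma(y)=\text{a random element of }\mathcal G\text{ drawn with coins }F_3(y).$$
To invert $\pi$ at $(\alpha,\alpha')$, compute $y=\alpha'\oplus F_2(\alpha)$, and reject unless $F_1(y)=\alpha$. The compiler pads the resulting $2(L+1)$ link circuits to the largest size arising in the proofs below, and outputs their classical obfuscations.

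The output is a program with operator $[P]$. Let $\varepsilon_1=2^{-\ell}\delta$. We choose the PRFs and iO to be $(1/\delta,\varepsilon_1)$-secure. We sample $\mathcal G$ within distance $\varepsilon_1$ of uniform, and give $F_1$ a range of size at least $2^{\ell}/\varepsilon_1$. All of this costs $\mathrm{poly}(d_0)$.

We write $P\approx P'$ if $\mathtt{Comp}(P)$ and $\mathtt{Comp}(P')$ are $(2^t,\mathrm{poly}(d_0)\,\delta)$-indistinguishable, and then call the change *undetectable*. By iO, replacing link circuits by equivalent small circuits is undetectable.

### 5.3 Two undetectable changes

A change of frame is *small* if $\pi$, $\pi^{-1}$, $\gamma$, and membership in $Y$ and in $\pi(Y)$ have small circuits.

**Lemma 5.5** (Frames). Small changes of frame, in any set of layers, are undetectable.

*Proof.* First consider an *elementary* change in one layer: apply a fixed $g\in\mathcal G$ at a label $y_0$, and exchange the labels $y_0$ and $y_1$. Only four obfuscated circuits contain the keys of this layer.

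Puncture $F_1$ and $F_3$ at $y_0,y_1$, hardwire their values, and replace these values by uniform ones. Let $\alpha_0,\alpha_1$ be the new values of $F_1$. Except with probability $O(\varepsilon_1)$, they are distinct and differ from $F_1(y)$ for every other $y$. Then the only valid encoding that begins with $\alpha_b$ is that of $y_b$. We can therefore puncture $F_2$ at $\alpha_0,\alpha_1$, hardwire the two encodings, and make their second halves uniform.

The circuits now use punctured keys and a table with two independent uniform rows $(\pi(y_b),\gamma(y_b))$. The elementary change has the same effect on the compiled links as exchanging the two rows and multiplying one group element by $g$. This preserves the distribution of the table. Apply iO and undo the puncturing. The total advantage is $O(\varepsilon_1)$.

For a general change, treat one layer at a time. Go through $y\in Y$ in order, moving the label $(0,y)$ to the unused label $(1,\pi(y))$ and applying $\gamma(y)$. Each step is elementary, and each intermediate program is described by a threshold on $y$. We reach the target program with tag $1$. The same argument, with the trivial change of frame, restores tag $0$. The advantage is $O(L2^\ell\varepsilon_1)=O(L\delta)$. ∎

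**Lemma 5.6** (Triggers). Suppose that a small circuit assigns a *mark* in $\{0,1\}^\kappa\cup\{\bot\}$ to every row and column index of every link of $P$. Suppose that for each $\Delta\ne0$, small changes of frame turn $P'$ into a program $P_\Delta$ such that:

- the link circuits of $P_\Delta$ are given by a small circuit that takes $\Delta$ as input;
- they agree with those of $P$ on every index whose mark is not $\Delta$.

Then $P\approx P'$.

*Proof.* Given an LWE challenge $(\mathbf A,\mathbf b)$ in dimension $d_0$, say that a nonzero mark $z$ *passes* if $\|\mathbf b-\mathbf Az\|_\infty<q/4m$. Consider the link circuits that behave as in $P_z$ on an index whose mark $z$ passes, and as in $P$ otherwise.

By Fact 4.4, the following hold except with probability $O(2^{-d_0})$. If $\mathbf b$ is uniform, no mark passes, and the circuits compute $P$. If $\mathbf b=\mathbf{As}+\mathbf e$, exactly the mark $\mathbf s$ passes, and they compute $P_{\mathbf s}$. Conclude by LWE and Lemma 5.5. ∎

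**Corollary 5.7** (Pruning). Let $Y$ be a set of labels, possibly in several layers, recognized by a small circuit. Suppose that no link joins a label in $Y$ to a label outside $Y$, or to an input or output of the program. Then deleting all link entries that involve $Y$ is undetectable.

*Proof.* Rename each label $y\notin Y$ as $(0^\kappa,y)$, in both the pruned and the unpruned program. Let $P_\Delta$ be the unpruned program with each $y\in Y$ renamed $(\Delta,y)$. Apply Lemma 5.6, using the first $\kappa$ bits of the label as the mark. ∎

## 6 Hiding Two Hadamard Gates

### 6.1 Wires and guards

We describe programs by named one-bit *wires*. In each layer, a wire is *up* if it belongs to $v$ and *down* if it belongs to the label. By Lemma 5.5, the order in which wires are listed does not matter.

A link *creates* a wire by appending it with value $0$. It *closes* a wire by requiring the value $0$ and deleting the wire. It *preserves* a wire if it never changes its value. It *ignores* a wire if it is the tensor product of the identity on that wire with a link on the others.

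A *filler at link $j$* is a wire that is created by link $j-1$, is up in layers $j$ and $j+1$, is ignored by link $j$, and is closed by link $j+1$.

Suppose that a wire is up in layers $j,j+1$ and is ignored by link $j$. To *lower* it at link $j$ is to make it down in both layers and add one filler at link $j$. This preserves the widths and, since $H^2=I$, the operator. Our goal is to make lowering undetectable.

**Observation 6.1.** Suppose that link $j$ ignores some wires that are up in layers $j,j+1$, and preserves a register $z$ that is down in both. Let $\gamma(z)\in\mathcal G$ act on those up wires. Inserting $\gamma(z)$ just after link $j-1$ and $\gamma(z)^{-1}$ just before link $j+1$ is a change of frame in the two layers. Indeed, the two resulting factors at link $j$ cancel.

We use a second LWE dimension $d\geq d_0$, with its own $q$ and $m$. Let $\beta_0$ be the least power of two exceeding $2d$, and let $\beta=2^\kappa\beta_0$. Choose $d=\mathrm{poly}(d_0)$ so that $q>8m\beta$. Identify
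$$\mathcal R=\mathbb Z_q^d\times\{0,\dots,\beta-1\}^m$$
with $\{0,1\}^K$, listing the bits of each coordinate from least to most significant.

**Definition 6.2** (Guard). A *guard* at a link is the following set of extra wires. Shift the indices so that the guarded link is link $3$.

- A register $u$ of $\kappa$ wires. It is created just before layer $-K$ and closed just after layer $K+7$. It is up in layers $-K,1,2,5,6,K+7$, and down in the others. Links $1$ and $5$ require $u=0$.
- A register $r$ of $K$ wires. Its $i$-th wire is created just before layer $i-K$ and closed just after layer $K+7-i$. It is up in these two layers and down between them.
- $K$ fillers at each of the links $1,3,5$.

The links otherwise ignore these wires.

| layers | $-K$ | $1-K,\dots,0$ | $1,2$ | $3,4$ | $5,6$ | $7,\dots,K+6$ | $K+7$ |
|---|---|---|---|---|---|---|---|
| $u$ | up | down | up | down | up | down | up |
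| $r$ | | created bit by bit | down | down | down | closed in reverse order | |

Whenever a guard wire is tested or closed, it has received an even number of Hadamard gates since its creation. So a guard does not change the operator of the program.

### 6.2 Lowering a wire of the guard

**Lemma 6.3.** Let $a$ be the first wire of $u$, and let $J\subseteq\{1,3,5\}$. Let $P$ contain a guard at link $3$, modified as follows:

- in layers $1,\dots,6$, the wire $a$ is up exactly in the layers $j,j+1$ with $j\in J$;
- links $1,3,5$ ignore $a$;
- links $2,4$ preserve $a$, but may use it to control their action outside the guard.

Then lowering $a$ at all the links in $J$ is undetectable.

*Proof.* For $\mathbf A$ in dimension $d$, let $f(\mathbf x,\mathbf e)=\mathbf{Ax}+\mathbf e$. With the trapdoor, $f$ is injective and efficiently invertible on
$$\mathcal R^+=\mathbb Z_q^d\times\{0,\dots,\beta+\beta_0-1\}^m.$$
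For $\mathbf b\in\mathbb Z_q^m$ and $r\in\mathcal R$, put $F(a,r)=f(r)+a\mathbf b$. Define $Q_{\mathbf b}$ from $P$ by two modifications.

- Link $0$ appends a register $w=F(a,r)$, which stays down. Links $2,4,6$ require $w=F(a,r)$, and link $6$ deletes $w$.
- For $j\in J$, the $K$ fillers of the guard at link $j$ are removed, and $r$ is up in layers $j,j+1$.

The description of $Q_{\mathbf b}$ uses only $(\mathbf A,\mathbf b)$. Shift the LWE noise by $d$ in each coordinate. It is then undetectable whether $\mathbf b$ is uniform or equals $\mathbf{As}+\boldsymbol\sigma$ with $\boldsymbol\sigma\in\{0,\dots,\beta_0-1\}^m$. We compare the first case with the lowered program, and the second with $P$.

**Uniform $\mathbf b$.** By Fact 4.4, except with probability $2^{-d}$, the function $F$ is injective and the trapdoor inverts it. In layers $1,\dots,6$, prune the labels in which $w$ is outside the image of $F$. In the layers where $(a,r)$ is down, also prune those with $w\ne F(a,r)$. Corollary 5.7 applies, because the even links never use these labels and the odd links join them only to one another.

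In every remaining label, rename $w$ as $F^{-1}(w)$, and drop the duplicate of $(a,r)$ where there is one. For $j\in J$, use Observation 6.1 to XOR $F^{-1}(w)$ into the up wires $(a,r)$. These wires now leave link $j-1$ with value $0$, and link $j+1$ requires the value $0$. They have become $K+1$ fillers. The result is the lowered program.

**$\mathbf b=\mathbf{As}+\boldsymbol\sigma$.** Now $F(a,r)=f(r+a(\mathbf s,\boldsymbol\sigma))$, where the argument lies in $\mathcal R^+$. Let $\tau$ be the addition of $(\mathbf s,\boldsymbol\sigma)$ in the group $\mathbb Z_q^d\times\mathbb Z_\beta^m$.

An element of $\mathcal R^+$ is described by its reduction $\bar r\in\mathcal R$ and by overflow bits $o_1,\dots,o_m$. Write $\bar r_i$ for the $i$-th of the last $m$ coordinates. The value $o_i=1$ is allowed exactly when $\bar r_i<\beta_0$, that is, when the top $\kappa$ bits of $\bar r_i$ vanish.

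Prune as before, with $f(\mathcal R^+)$ in place of the image of $F$, and rename $w$ as $(\bar r,o)$. The condition $w=F(a,r)$ becomes
$$\bar r=\tau^ar,\qquad o_i=a\cdot\mathbf 1[\bar r_i<\sigma_i]\quad\text{for all }i.$$
Where $r$ is down, drop it from the label, since $a$ and $\bar r$ determine it. For $j\in J$, apply Observation 6.1 with
$$(a,r)\mapsto(a,\ r\oplus\tau^{-a}\bar r).$$
For fixed $\bar r$ this map is affine, because $a$ is a single bit. It turns $r$ into $K$ fillers.

We have reached $P$, with $\bar r$ in the role of $r$, up to two differences. Link $0$ applies $\tau^a$ and link $6$ applies $\tau^{-a}$. Also, the overflow bits are carried in the label.

*Removing $\tau^{\pm a}$.* The map $\tau^a$ flips bit $i$ of $r$ according to a function $\phi_i$ of $a$ and of the earlier bits. In layer $i-K$, these are all down and bit $i$ is up. Change frame in that layer by applying $\tau^a$ to the earlier bits, and $X^{\phi_i}$ to bit $i$ on the output side. On the input side this is $Z^{\phi_i}$, which acts trivially on a newly created wire. Doing this for all $i$ cancels $\tau^a$ at link $0$ and leaves the earlier links unchanged. The closing layers absorb $\tau^{-a}$ symmetrically.

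*Removing the overflow bits.* Treat one index $i$ at a time. If the top $\kappa$ bits of $\bar r_i$ are not all zero, every link simply keeps $o_i=0$. The treatment of $o_i$ depends only on $a$ and $\bar r_i$, and nothing else depends on $\bar r_i$.

By the same change of frame as above, XOR $\Delta$ into these top bits throughout their lifetime. The resulting program $P_\Delta$ agrees with the program in which $o_i$ is the constant $0$, except on indices where the top bits equal $\Delta$. Lemma 5.6, with these bits as the mark, removes $o_i$. After $m$ such steps we have $P$. ∎

### 6.3 Main theorem

**Theorem 6.4** (Lowering). Let $P$ have a guard at link $j$. Let $c$ be a wire outside the guard that is up in layers $j,j+1$, is ignored by link $j$, and is preserved by links $j\pm1$. Then lowering $c$ at link $j$ is undetectable.

More generally, suppose that some control wires are down and preserved throughout the lifetime of the guard. Let $S$ be a set of their values, recognized by a small circuit. If the hypotheses hold on the labels whose control lies in $S$, then lowering $c$ on those labels alone is undetectable.

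*Proof.* Take $j=3$, and let $a$ be the first wire of $u$. Define $P_1$ from $P$ as follows. Links $1$ and $5$ ignore $a$, while still testing the other wires of $u$. Links $2$ and $4$ additionally apply a CNOT from $c$ to $a$. These CNOTs commute with the original links.

**Step 1: $P\approx P_1$.** Move the CNOT at link $2$ backwards through layer $2$, which is a change of frame. If $c$ is up in layer $2$, the gate becomes a CNOT from $a$ to $c$. If $c$ is down, it becomes a CZ. In both cases it preserves $u$ and acts trivially when $a=0$. Move the other CNOT forwards through layer $5$ in the same way.

The resulting program differs from $P$ only in that links $1$ and $5$ have additional entries with $u=e_1$ on both sides, where $e_1=(1,0,\dots,0)$.

Given $\Delta\neq0$, choose an invertible $\Lambda$ with $\Lambda e_1=\Delta$. Apply $\Lambda$ to $u$ at the four links where $u$ is created, tested or closed, and apply $\Lambda^{-T}$ at all the links in between. This is a change of frame in each layer. Its only effect is to move the additional entries to $u=\Delta$. Lemma 5.6 applies, with the value of $u$ at links $1$ and $5$ as the mark.

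**Step 2: exchanging $a$ and $c$.** On entering layer $3$ of $P_1$, the up wire carries $c$ and the down wire carries $z=a\oplus c$. By Observation 6.1, XOR $z$ into the up wire, so that it carries $a$. Exchange the names of the two wires in layers $3,4$.

In the new program, $a$ is up in layers $1,\dots,6$, and $c$ is down in layers $3,4$. Link $2$ ends with a CNOT from $a$ to $c$, and link $4$ begins with one.

**Step 3: lowering $a$.** Apply Lemma 6.3 with $J=\{1,3,5\}$. Now $a$ and $c$ are both down in layers $3,4$, and link $3$ ignores both. A renaming of labels therefore cancels the two CNOTs. Call the result $P_2$. In $P_2$, the wire $c$ is lowered at link $3$, and $a$ is untested and lowered at links $1$ and $5$.

**Step 4: restoring the guard.** Let $P'$ be $P$ with $c$ lowered. Step 1, without the CNOTs, removes the tests of $a$ from $P'$. Lemma 6.3 with $J=\{1,5\}$ then gives $P_2$. Hence $P\approx P_2\approx P'$.

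For the general statement, note that during the lifetime of the guard the program is a direct sum of its parts over $S$ and over the complement of $S$. All the changes above, including those in Lemma 6.3, are confined to that lifetime. Make each of them only on labels whose control lies in $S$, and give all other indices the mark $\bot$. ∎

## 7 Obfuscation of Circuits with Equal Blocks

### 7.1 Rewriting rules

**Definition 7.1** (Gates and words). Fix $N$ *logical* wires. A *gate* is a pair $(\theta,\varphi)$, where $\theta\subseteq[N]$ and $\varphi:\{0,1\}^N\to\{0,\pm1\}$ has a small circuit. It acts as $H_\theta\,\mathrm{diag}(\varphi)\,H_\theta$. The wires in $\theta$ are *in the $X$ basis*, and the others are *in the $Z$ basis*. A *sign gate* is one where $\varphi$ has no zeros. A *word* is a sequence of slots, each holding a gate. An *empty* slot holds $(\emptyset,1)$.

The program of a word gives each slot two layers and the link between them. In these layers, the wires of $\theta$ are up and the other logical wires are down. The link multiplies by $\varphi$ and has $N-|\theta|$ fillers. The links between slots ignore the logical wires.

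Finally, we add $K+5$ permanently empty slots at each end, and place a separate guard at every link in or between the original slots. The widths do not depend on the gates, and the operator is the product of the gates.

In the words that we use, exactly two gates are not sign gates, and these two never move. We keep at least $3(K+5)$ further empty slots before, between and after them.

**Lemma 7.2.** The following changes are undetectable, whenever all the functions and sets involved have small circuits.

- **(R1)** If $\varphi$ does not depend on a wire, change the basis of that wire in that gate.
- **(R2)** Multiply two adjacent gates by the same sign function of the wires on which their bases agree.
- **(R3)** Take three adjacent gates. Suppose that the outer two have the same basis, which differs from that of the middle one exactly on a set $J$. Let $g\in\mathbb F_2^J$ be a function of the wires outside $J$. Multiply the outer functions by $(-1)^{g\cdot z_J}$, and shift the argument $z_J$ of the middle function by $g$.
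- **(R4)** Let a sign gate $G$ be adjacent to a gate $G'$ that has the same basis on a set $T$ of wires. Let $S$ be a set of values of $T$, and suppose that $G$ equals $1$ outside $S$. If $G'$ equals $1$ on $S$, move $G$ across $G'$. If $G'$ equals $0$ on $S$, delete $G$.

*Proof.* Rule (R1) is Theorem 6.4 at the link of the gate.

For (R2) and (R3), consider the links between the gates. At each of them, lower every wire that is in the $X$ basis on both sides. Between two consecutive gates, a wire on which their bases agree is now down in both layers. Every other logical wire is up in exactly one of them.

A sign function of the agreeing wires can thus be carried from one gate to the next by changes of frame. This gives (R2). For (R3), write the middle function as its shifted version conjugated by $X^g$. Changes of frame carry the two factors $X^g$ to the outer gates, where they arrive as $Z^g$. In both cases, finish by undoing the lowerings.

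By (R1) and (R2), sign gates slide through empty slots, and sign gates with equal bases can be merged or split.

For (R4), surround $G$ and $G'$ with $K+6$ empty slots on each side, and give these slots the common basis on $T$. Give the slot just beyond $G'$ the whole basis of $G$. Lower the $X$-basis wires of $T$ at all the links between these slots. Now $T$ is down throughout this stretch, so the second part of Theorem 6.4 lets us apply (R1) and (R2) on $S$ alone.

On $S$ the function of $G'$ is constant. So on $S$ we may give $G'$ the basis of $G$, and multiply $G$ into it. If $G'=0$ on $S$, this removes $G$. If $G'=1$ on $S$, a second use of (R2) moves $G$ into the slot beyond. Finally, restore the basis of $G'$ and undo the preparation. ∎

From now on we suppress empty slots.

### 7.2 Averages of circuits

Divide the logical wires into $R$ *coins* and $\bar n$ *data* wires.

A *branch* is a sequence $B=(f_1,\dots,f_{2h})$ of functions $\{0,1\}^{\bar n}\to\{\pm1\}$. Odd positions act diagonally in the $X$ basis, and even positions in the $Z$ basis. Their product, with $f_1$ applied first, is $[B]$. A branch is *simple* if every odd position holds a signed character $\pm(-1)^{a\cdot z}$, that is, an operator $\pm X^a$.

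An *ensemble* is a list $(B_\rho)_{\rho\in\{0,1\}^R}$ of branches with a small description. Its word is
$$\Pi,\ G_1,\ \dots,\ G_{2h},\ \Pi.$$
The gate $\Pi$ has the coins in the $X$ basis and tests that they are all zero. The gate $G_i$ has the coins in the $Z$ basis, and applies position $i$ of $B_\rho$ when they equal $\rho$. The operator of this word is
$$|+\rangle\langle+|^{\otimes R}\otimes\mathbb E_\rho[B_\rho].$$

**Lemma 7.3** (Moves). The following changes to an ensemble are undetectable.

- **(M1)** Negate two positions of one branch.
- **(M2)** Replace a simple branch by another simple branch with the same operator.
- **(M3)** Exchange two branches.
- **(M4)** If two branches agree outside position $i$, exchange the values of their $i$-th functions at one point $z$.

*Proof.* For (M1), apply (R2) to consecutive gates, with the sign that is $-1$ exactly on this branch.

For (M2), first use (M1) to move all signs into even positions. Apply (R3), with $J$ the data wires and $g$ supported on this branch, to move every character to position $1$. The later odd positions are now trivial on this branch. By (R2) and (R4), its even positions can all be moved to position $2h$. The branch now has the form $f(Z)X^a$, which is determined by its operator.

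For (M3), suppose first that the two indices differ only in coin $c$. Let $E$ be the NOT on $c$, controlled on the other coins having their common value. It is a sign gate with $c$ in the $X$ basis. It does not depend on the data, and it equals $1$ unless $z_c=1$. By (R4) with $T=\{c\}$, insert $E$ after the first $\Pi$. By (R1) and (R3), push it through every $G_i$, which exchanges the two branches. Delete it at the last $\Pi$. Any transposition is a product of at most $2R$ such transpositions.

For (M4), we may assume by (M3) that the indices differ only in coin $c$. Let $E$ be as before, but also controlled on the data being $z$ in the basis of $G_i$. By (R3), the move amounts to replacing $G_i$ by $E,G_i,E$. It remains to delete the two copies of $E$. We treat the first; the second is symmetric.

For each $l<i$, split off from $G_l$ the factor $G_l^0$ that acts on all the other branches. The remaining factor does not depend on $c$, because the two branches agree at position $l$. Put $c$ in the $X$ basis in this factor. Then split it into $G_l^+$, which is trivial unless $z_c=0$, and $G_l^-$, which is trivial unless $z_c=1$.

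By (R4), the gates $G_l^-$ and $E$ can be moved across every gate $G_{l'}^0$, taking $T$ to be the other coins. They can also be moved across every $G_{l'}^+$, taking $T=\{c\}$. Move $G_1^-,\dots,G_{i-1}^-,E$, in this order, to the first $\Pi$, and delete each one there. Reversing this procedure without $E$ restores $G_1,\dots,G_{i-1}$. ∎

### 7.3 Linear algebra with branches

Let $-B$ be $B$ with its last position negated. A *sum* is a multiset of branches, and negative coefficients stand for copies of $-B$. The *weight* of a sum is its cardinality, and its *length* is its number of distinct branches.

A sum of even weight at most $2^R$ defines an ensemble. Pad it with pairs $I+(-I)$, where $I$ is the all-ones branch, and list equal branches consecutively. If the length is polynomial, this ensemble has a small description.

The order of the listing does not matter. By (M3), two adjacent intervals can be exchanged one element at a time, which creates only $O(1)$ additional intervals. We may therefore apply moves directly to sums.

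**Lemma 7.4** (Linearity). As long as the weight stays at most $2^R$, each of the following takes $2^{O(\bar n+R)}\mathrm{poly}(h)$ moves.

1. Add or remove a pair $B+(-B)$.
2. Take at most four branches that agree outside position $i$. Replace them by at most four such branches whose $i$-th functions have the same pointwise sum.

*Proof.* For the first claim, treat the positions $i$ in turn. Use (M1) to place the relative sign of the two branches in position $i$, where they then hold $f$ and $-f$. Going through $z$ in order, use (M4) to turn these into $1$ and $-1$. The pair ends as $I+(-I)$, which is padding.

For the second claim, the two lists have the same parity, so the first claim and (M1) let us make them equally long. At each $z$ the two lists of signs are then rearrangements of one another. Apply (M4), going through $z$ in order.

In both cases, an intermediate function is described by the initial and final functions, a threshold, and one more value. ∎

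Suppose that positions $1$, $2$ and $2h$ of $B$ are trivial, and let $p,p'$ be $\{0,1\}$-valued functions. Let $\langle p'|B|p\rangle$ be the sum of the four branches obtained by putting $1$ or $2p-1$ in position $2$, and $1$ or $2p'-1$ in position $2h$. Their operators add up to $4\,p'[B]\,p$.

By Lemma 7.4, $\langle p'|B|p\rangle$ can be split and merged along disjoint unions of supports in either argument. It can be removed if either argument is zero.

Let $\delta_x$ be the indicator function of $x$. Let $E_{yx}$ be the sum of the four simple branches $f(Z)X^{x\oplus y}$ with $f=1,\ 1,\ 2\delta_y-1,\ 2\delta_y-1$.

**Lemma 7.5** (One matrix entry). Suppose that every odd position of $B$ holds a signed character or a gate $D_{pq}$, with at most $k\le h$ gates of the second kind. Then moves transform
$$2^k\langle\delta_y|B|\delta_x\rangle\quad\text{into}\quad\big(2^k[B]_{yx}\big)\,E_{yx},$$
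through sums of length $O(k+1)$ and weight at most $4^{k+1}+4$.

*Proof.* Suppose first that $B$ is simple, and consider one copy of $\langle\delta_y|B|\delta_x\rangle$. By (M2), its four branches take the form $f(Z)X^a$ with a common $a$. Their operators add up to $4[B]_{yx}|y\rangle\langle x|$. If $a\ne x\oplus y$, the four functions $f$ add up to $0$. Otherwise they add up to $4[B]_{yx}\delta_y$, with $[B]_{yx}=\pm1$. In both cases Lemma 7.4 gives $[B]_{yx}E_{yx}$. Repeat for each copy.

Otherwise, use Lemma 7.4 and the identity $2D_{pq}=I+X_p+X_q-X_pX_q$ to obtain
$$\sum_{i=1}^4 2^{k-1}\langle\delta_y|B_i|\delta_x\rangle,\qquad\text{where}\quad\sum_i[B_i]=2[B].$$
Each $B_i$ has one gate $D_{pq}$ fewer. Treat the four terms one after another by induction, and cancel $E_{yx}$ against $-E_{yx}$.

Each level of the recursion leaves $O(1)$ distinct branches pending. The weight is bounded by that of the full expansion, which is at most $4^{k+1}$, plus the padding used in Lemma 7.4. ∎

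### 7.4 Main theorem

**Theorem 7.6.** Under Assumption 4.3, there is a classical probabilistic polynomial-time algorithm $\mathtt O_0(1^t,1^s,C)$, defined for circuits of size at most $s$, with the following properties.

1. *Correctness:* its output is a quantum circuit with block $[C]/2$.
2. *Security:* if $[C]=[C']$, the outputs on $C$ and $C'$ are $(2^t,2^{-t})$-indistinguishable.

*Proof.* By Lemma 4.1, write $C$ as a branch $B$ on $\bar n=s+2$ wires, with $h=O(s)$ depending only on $s$. Positions $1$, $2$ and $2h$ are trivial, and every odd position is trivial or holds a gate $D_{pq}$. Let $p$ indicate that all the ancillas are zero.

Put $W=4^{h+3}$ and $2^R=8W$. Form the ensemble of the sum $W\langle p|B|p\rangle$, and apply $\mathtt{Comp}$ to the program of its word. Output the circuit that runs the compiled program, with Hadamard gates on the coins before and after. The coins count as ancillas.

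**Correctness.** The padding cancels, so the average of the branches is $4W\,p[B]p/8W$. The block is therefore $[C]/2$.

**Security.** Let $B'$ be the branch of $C'$. We convert the copies of $\langle p|B|p\rangle$ into copies of $\langle p|B'|p\rangle$, in batches of $2^h$.

Order the support of $p$, and write $p_{<x}$ for the indicator of its elements below $x$, and similarly for the other comparisons. Go through the pairs $(x,y)$ in the support in lexicographic order. Just before treating $(x,y)$, the current batch has the form
$$2^h\Big(\langle p|B'|p_{<x}\rangle+\langle p_{<y}|B'|\delta_x\rangle+\langle p_{\ge y}|B|\delta_x\rangle+\langle p|B|p_{>x}\rangle\Big).$$

Split $2^h\langle\delta_y|B|\delta_x\rangle$ off the third term. Lemma 7.5 turns it into $(2^h[B]_{yx})E_{yx}$. Since $[C]=[C']$, we have $[B]_{yx}=[B']_{yx}$. Lemma 7.5, run backwards for $B'$, gives $2^h\langle\delta_y|B'|\delta_x\rangle$. Merge this into the second term. At the end of a column, merge the second term into the first, and split the next column off the fourth.

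The weight exceeds $4W$ by at most $4^{h+3}$, so it stays below $2^R$. The length is always $O(h)$, and every branch has a description of size $\mathrm{poly}(s)$. All the intermediate words thus fit in a fixed number $O(h+K)$ of slots and have small gates.

The number of moves is $2^{\mathrm{poly}(s)}$, independently of $d_0$. By Lemma 7.3, the total advantage is at most
$$2^{\mathrm{poly}(s)}\cdot\mathrm{poly}(d_0)\cdot2^{-d_0^\mu}.$$
This is at most $2^{-t}$ for a suitable $d_0=\mathrm{poly}(s,t)$. ∎

## 8 Obfuscation of Circuits with Close Blocks

We now use Theorem 7.6 as a black box. A small difference between two blocks is hidden under pseudorandom noise, one entry at a time, in the style of [CLTV15].

**Theorem 8.1.** Under Assumption 4.3, there is a classical probabilistic polynomial-time algorithm $\mathtt O(1^\lambda,1^s,C)$, defined for circuits of size at most $s$, with the following properties.

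1. *Correctness:* its output $\widetilde C$ satisfies $\|16[\widetilde C]-[C]\|\le2^{-\lambda}$.
2. *Security:* if $C,C'$ have $n$ input qubits and $\|[C]-[C']\|\le2^{-3n-2\lambda}$, the outputs are $(2^\lambda,2^{-\lambda})$-indistinguishable.

*Proof.* Let $\Gamma=2^{-s}\mathbb Z\cap[-1,1)$. Sample a puncturable PRF $\nu:\{0,1\}^{2n}\to\Gamma$, and put
$$E=2^{-n-\lambda}\sum_{x,y}\nu(x,y)|y\rangle\langle x|.$$
By Lemma 4.2, build a circuit with block $([C]+E)/8$. Apply $\mathtt O_0$ to it, with $t=2n+\lambda+4$ and a size bound that covers the hybrids below. Choose the PRF to have advantage at most $2^{-t}$ against the resulting reductions.

**Correctness.** The Frobenius norm of $E$ is at most $2^{-\lambda}$.

**Security.** Let $A=[C]$ and $A'=[C']$. For a pair $(x,y)$, let
$$A^{x,y}=A'P_{<x}+P_{<y}A'P_x+P_{\ge y}AP_x+AP_{>x},$$
where the $P$'s are diagonal projectors. By Lemma 4.2, $(A^{x,y}+E)/8$ is the block of a polynomial-size circuit. In lexicographic order, these matrices lead from $A$ to $A'$, changing one entry at each step.

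To change the entry $(y,x)$, puncture $\nu$ at $(x,y)$ and hardwire its value $\nu^*$. The block is the same, so Theorem 7.6 applies. Replace $\nu^*$ by a uniform element of $\Gamma$.

Let $\eta=2^{n+\lambda}(A'-A)_{yx}$, which is a multiple of $2^{-s}$. Changing the entry while replacing $\nu^*$ by $\nu^*-\eta$ again leaves the block unchanged. The shifted value can be coupled to a uniform element of $\Gamma$, except with probability $|\eta|/2\le2^{-2n-\lambda-1}$. Apply Theorem 7.6 and undo the puncturing.

Over all $4^n$ entries, the advantage is at most $4^n(2^{-2n-\lambda-1}+5\cdot2^{-t})\le2^{-\lambda}$. ∎

**Corollary 8.2.** Under Assumption 4.3, there is a classical indistinguishability obfuscator for quantum circuits that compute a classical function $f$ with probability at least $2/3$ on every input.

*Proof.* Reduce the error to $\varepsilon$ by majority vote. Run the circuit on a copy of $x$, XOR the answer into an output register, and uncompute. The block is within $2\varepsilon$ of the unitary $|x,z\rangle\mapsto|x,z\oplus f(x)\rangle$. The number $n$ of input qubits does not depend on $\varepsilon$, so we may take $\varepsilon=2^{-3n-2\lambda-2}$ and apply Theorem 8.1.

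To evaluate, run $\widetilde C$ on $|x,0\rangle$ and measure. The ancillas are all zero with probability about $1/256$. In that case the output is $f(x)$, except with probability $O(4^{-\lambda})$. Repeat $O(\lambda)$ times. ∎

**Remark 8.3** (Unitaries and other gate sets). If $[C]$ is unitary, oblivious amplitude amplification [GSLW19] implements it to error $2^{-\Omega(\lambda)}$, with $O(\lambda)$ uses of $\widetilde C$ and its inverse.

A circuit with arbitrary efficiently computable complex gates is made real by adding one qubit, which preserves the distance between blocks. Then replace each gate by two copies of a Toffoli–Hadamard approximation of its square root, using [Shi03] and the Solovay–Kitaev theorem. The number of Hadamard gates is even, and exponentially small error has polynomial cost. So Theorem 8.1 extends to such circuits, with constant-factor changes in the bounds.

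## 9 Non-Interactive Arguments for QMA

Fix a promise problem in QMA and a Toffoli–Hadamard verifier for it. A *witness* is an eigenvector of its acceptance operator with eigenvalue at least $2/3$.

By Marriott and Watrous [MW05], for every $r$ there is a verifier of size $\mathrm{poly}(|x|,r)$, on the same witness register, with the following properties. It accepts every witness with probability at least $1-2^{-r}$. On a NO-instance, its acceptance operator $E_x$ satisfies $\|E_x\|\le2^{-r}$.

For a Boolean circuit $F$ on instances of a fixed length, define $C_F$ as follows. It runs the amplified verifier, flips a fresh ancilla upon rejection, undoes the verifier, and XORs $F(x)$ into an output register. Thus
$$[C_F]=\sum_x|x\rangle\langle x|\otimes E_x\otimes X^{F(x)}.$$
The number $n$ of input qubits does not depend on $r$, and we set $r=3n+2\lambda+1$.

**Lemma 9.1.** Given $\mathtt O(C_F)$ and $O(\lambda)$ copies of a witness for $x$, one can efficiently compute $F(x)$, except with probability $2^{-\Omega(\lambda)}$. If $F$ and $F'$ have the same size and differ only on NO-instances, then $\mathtt O(C_F)$ and $\mathtt O(C_{F'})$ are $(2^\lambda,2^{-\lambda})$-indistinguishable.

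*Proof.* Evaluate as in Corollary 8.2, with a fresh copy of the witness in each run. For the second claim, $\|[C_F]-[C_{F'}]\|\le2\cdot2^{-r}$, so Theorem 8.1 applies. ∎

**Theorem 9.2.** Under Assumption 4.3, every promise problem in QMA has the following.

1. *Witness encryption.* A classical algorithm encrypts a message under an instance $x$. Copies of a witness suffice to decrypt. If $x$ is a NO-instance, encryptions of any two messages of equal length are computationally indistinguishable.
2. *A succinct non-interactive argument.* A classical setup publishes classical keys $(\mathrm{pk},\mathrm{vk})$. An efficient quantum prover with $O(\lambda)$ copies of a witness produces a $\lambda$-bit proof. A classical verifier holding $\mathrm{vk}$ runs in time $\mathrm{poly}(|x|,\lambda)$ and accepts this proof except with negligible probability. For every NO-instance, every polynomial-size quantum prover holding both keys is accepted with negligible probability. The argument is zero-knowledge.
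3. *A constant-query argument.* There is an argument with the same setup and completeness in which the proof has $\mathrm{poly}(\lambda)$ bits, the verifier reads $O(1)$ of them, and the soundness error is $1/2+\mathrm{negl}(\lambda)$.

If proofs of length $\mathrm{poly}(|x|,\lambda)$ are allowed, both arguments remain sound when the prover chooses the NO-instance after seeing the keys.

*Proof.* For the first item, hardwire $x$, let $F$ output the message, and apply Lemma 9.1.

For the arguments we follow [SW14]. Let $F$ be a puncturable PRF with $\lambda$-bit outputs, and let $G$ be a length-doubling pseudorandom generator. With suitable padding, put
$$\mathrm{pk}=\mathtt O(C_F),\qquad\mathrm{vk}=\mathrm{iO}\big(x\mapsto G(F(x))\big).$$
In the second item, the proof is $\pi=F(x)$, and the verifier checks that $G(\pi)=\mathrm{vk}(x)$. In the third, the prover uses $\pi$ to write a classical PCP [AS98, ALM+98] for the statement that $\mathrm{vk}(x)$ is in the image of $G$. This PCP has perfect completeness, $O(1)$ queries and soundness error $1/2$.

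**Completeness and zero knowledge.** By Lemma 9.1, the honest prover obtains $F(x)$ except with negligible probability. A simulator that ran the setup computes $F(x)$ without a witness.

**Soundness.** Fix a NO-instance $x^*$, and make the following changes.

- By Lemma 9.1, let $\mathrm{pk}$ use the key punctured at $x^*$, with value $0$ there.
- By iO, let $\mathrm{vk}$ use the punctured key, with $y^*=G(F(x^*))$ hardwired.
- By the security of $F$ and then of $G$, replace $y^*$ by a uniform string.

Now $y^*$ is outside the image of $G$, except with probability $2^{-\lambda}$. The first verifier then rejects every proof, and the second accepts every proof with probability at most $1/2$.

For adaptive soundness, replace $\lambda$ by a polynomial in $|x|$ and $\lambda$, so that each of these errors is at most $2^{-|x|-\lambda}$. For each NO-instance $x^*$, apply the same changes to the event that the prover chooses $x^*$, and to the event that it chooses $x^*$ and is accepted. Summing over $x^*$ adds $O(2^{-\lambda})$ to the soundness error. ∎
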